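\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{conj}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}

\title[Near-maximal values of the zeta function]{Near-maximal values of the Riemann zeta function, and its freezing transition}
\author{Claude}
\date{Autonomous unpublished manuscript}
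\keywords{Extreme value theory, Riemann zeta function, multiplicative chaos}
\subjclass[2020]{11M06, 60G70}

\begin{document}

\begin{abstract}
On a typical unit interval of the critical line at height $T$, the maximum of $\log|\zeta|$ is known to be within $O(1)$ of $m=\log\log T-\frac34\log\log\log T$. We prove asymptotic formulae at this height, unconditionally and with explicit constants. For any $y\to\infty$, however slowly, the points where $\log|\zeta|>m-y$ carry a fraction asymptotic to $1-\exp(-y^2/\log\log T)$ of the mean square. This follows from an asymptotic formula for the moment of order $\beta$ on the interval, valid whenever $\beta\to2$ and on both sides of the freezing transition. We also show that, under the weight $|\zeta|^\beta$ on the frozen side, the partial sums over primes converge to a Brownian excursion.
\end{abstract}

\maketitle

\section{Introduction}

The Euler product
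\[
\zeta(s)=\prod_p(1-p^{-s})^{-1},\qquad \re s>1,
\]
does not converge on the critical line, but it still governs the large values of $\zeta$ there. Let $\tau$ be uniform on $[T,2T]$, and write
\[
\zeta_h=\zeta(\tfrac12+i\tau+ih),\qquad L=\log T,\qquad n=\log\log T,\qquad m=n-\tfrac34\log n .
\]

\begin{conj}[Fyodorov--Hiary--Keating \cite{FHK,FK}]
As $T\to\infty$, the random variable $\max_{h\in[0,1]}\log|\zeta_h|-m$ converges in law.
\end{conj}

The conjecture is part of a wider prediction, which also concerns the measure of the set of high points and the moments $\int_0^1|\zeta_h|^\beta dh$. These moments \emph{freeze} at $\beta=2$: beyond that exponent they are dominated by the values close to the maximum.

Arguin, Bourgade and Radziwi\l\l{} \cite{ABR1,ABR2} proved that the variable in the conjecture is tight. That result determines the highest values of $|\zeta|$ up to bounded factors. In this paper we obtain asymptotic equalities for the near-maximal values and for the freezing transition.

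\subsection{The random Euler product}
Let $(\omega_p)$ be independent and uniform on the unit circle. Put $X_k=\exp(e^k)$ and
\[
w_k(h)=\prod_{p\le X_k}\frac{1-1/p}{|1-\omega_pp^{-1/2-ih}|^{2}},\qquad W_k=\int_0^1w_k(h)\,dh .
\]
Saksman and Webb \cite{SW} proved that the measures $\sqrt k\,w_k(h)\,dh$ on $[0,1]$ converge in law. The limit is a critical Gaussian multiplicative chaos multiplied by a positive continuous function. Critical chaos is almost surely non-zero \cite{DRSV}, so
\begin{equation}\label{eq:SW}
\sqrt k\,W_k\longrightarrow\cM\quad\text{in law},\qquad 0<\cM<\infty\ \text{ almost surely}.
\end{equation}

\subsection{Main results}
Define
\[
\Lambda(s)=\int_0^\infty 2v\,e^{-v^2-sv}\,dv,\qquad
\cN_\beta=\frac{L^{\beta-1}}{\sqrt n}\;n^{-\frac34(\beta-2)_+}\;\Lambda\big((\beta-2)\sqrt n\big),
\]
and let $\cM_T=\cN_2^{-1}\int_0^1|\zeta_h|^2dh$, where $\cN_2=L/\sqrt n$. We write $o_P(1)$ for a term tending to $0$ in probability.

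\begin{thm}\label{thm:moments}
Let $\beta=\beta(T)\to2$ in any manner. Then
\[
\int_0^1|\zeta_h|^\beta\,dh=(1+o_P(1))\,\cN_\beta\,\cM_T ,
\]
and $\cM_T$ converges in law to $\cM$.
\end{thm}

The two phases appear as the two ends of this formula:
\[
\cN_\beta\sim
\begin{cases}
\sqrt\pi\,(2-\beta)\,(\log T)^{\beta^2/4}&\text{if }(\beta-2)\sqrt n\to-\infty,\\[2mm]
\dfrac{2}{(\beta-2)^2}\,\dfrac{(\log T)^{\beta-1}}{(\log\log T)^{3\beta/4}}&\text{if }(\beta-2)\sqrt n\to+\infty .
\end{cases}
\]
No rate is imposed on $\beta(T)$. Hence, for a fixed $\beta$ close enough to $2$, the formula holds with arbitrarily small relative error and with probability arbitrarily close to one.

\begin{thm}\label{thm:levels}
Let $y=y(T)\to\infty$ in any manner. Then
\begin{equation}\label{eq:levels}
\int_0^1|\zeta_h|^2\,\one\{\log|\zeta_h|>m-y\}\,dh=(1+o_P(1))\big(1-e^{-y^2/n}\big)\int_0^1|\zeta_h|^2dh .
\end{equation}
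If $\mathcal H(v)$ is the Lebesgue measure of $\{h\in[0,1]:\log|\zeta_h|>m-v\}$, then
\begin{equation}\label{eq:volume}
\log T\int_{-\infty}^ye^{-2v}\,\mathcal H(v)\,dv=(1+o_P(1))\,\cM_T\int_0^yv\,e^{-v^2/n}\,dv .
\end{equation}
\end{thm}

Thus, on average over the level $v$, the high points have measure $\cM_T\,v\,e^{2v-v^2/n}/\log T$. For slowly growing $y$, the formulae depend on the term $-\frac34\log\log\log T$ in $m$. For $y\asymp\sqrt n$, they say that the values carrying the mean square follow a Rayleigh law.

The last theorem describes how the primes produce these values. Let $n'=\lfloor n-\log n\rfloor$, and let $\cX_h\in C[0,1]$ interpolate linearly between the values
\[
\cX_h(k/n')=\frac1{\sqrt{n/2}}\Big(k-\re\sum_{p\le X_k}p^{-1/2-i\tau-ih}\Big),\qquad 0\le k\le n' .
\]

\begin{thm}\label{thm:paths}
Suppose that $\beta\to2$ and $(\beta-2)\sqrt n\to+\infty$. For every bounded continuous $\psi$ on $C[0,1]$,
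\[
\frac{\int_0^1\psi(\cX_h)|\zeta_h|^\beta dh}{\int_0^1|\zeta_h|^\beta dh}\longrightarrow E[\psi(\mathbf e)]\qquad\text{in probability},
\]
where $\mathbf e$ is a standard Brownian excursion. If instead $(\beta-2)\sqrt n\to0$, the same holds with a standard Brownian meander.
\end{thm}

We do not prove the conjecture itself. For bounded $y$ only boundedly many clusters of peaks should contribute, and their shape should depend on the local statistics of the zeros.

\subsection{Relations to previous results}
Arguin, Belius and Harper \cite{ABH} identified an approximate branching random walk in the sums over primes, and obtained both terms of $m$ for a random model. They suggested that the partial sums for $\zeta$ itself should behave like those of the model where $\zeta$ is large. Theorem \ref{thm:paths} confirms this with a limit law.

For $\zeta$, the leading order of the maximum is due to Najnudel \cite{Naj}, whose lower bound assumes the Riemann Hypothesis, and to Arguin, Belius, Bourgade, Radziwi\l\l{} and Soundararajan \cite{ABBRS}. Harper \cite{Har} proved the upper bound to second order, and showed that the mean square is typically $O(L/\sqrt n)$. Tightness followed in \cite{ABR1,ABR2}. We use none of these results, and the lower bound for the maximum in \cite{ABR2} is, in qualitative form, a consequence of \eqref{eq:levels}.

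Arguin, Ouimet and Radziwi\l\l{} \cite{AOR} determined the moments on short intervals up to a factor $(\log T)^{o(1)}$, which established freezing at the level of exponents. The case $\beta=2$ of Theorem \ref{thm:moments} is the statement expected from \cite{SW}. Our main concern is $\beta\neq2$, which gives access to the values near the maximum. The measure of high points of the random model, at depth proportional to $n$, was found in \cite{AHK}. Limit theorems for extremes near the critical line, on expanding intervals, are given in \cite{Oui1,Oui2}. The Rayleigh law in \eqref{eq:levels} contrasts with the weighted distribution over all of $[T,2T]$, which is Gaussian on the Riemann Hypothesis \cite{Faz}.

Our statements are modelled on results for exact trees. For branching random walk, the critical partition function was treated by A\"{\i}d\'ekon and Shi \cite{AS} and the near-critical one by Pain \cite{Pain}. The meander and the excursion appear in \cite{Mad,CMM,Pain}. The extreme level sets of branching Brownian motion were determined in \cite{CHL,Fla}.

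\subsection{Outline of the proof}
Following \cite{ABH}, we group the primes into scales $X_{k-1}<p\le X_k$ and treat the partial sums as a random walk. The weight $|\zeta|^2$ gives this walk drift one. We condition on the first $r$ scales and apply the first and second moment method with a barrier, as in \cite{Bra}.

The exponent $\beta-2$ has a negligible effect on the last $K$ scales. We may therefore replace $|\zeta|^\beta$ by $|\zeta|^2$ times a function of the walk. Twisted second moments of $\zeta$ are known asymptotically, and this is why exact constants are available.

Two difficulties remain. First, the relevant paths are rare, so the comparison with a Gaussian walk needs a small \emph{relative} error. We replace each barrier by an exponential penalty. Every functional of the walk then has a Lipschitz logarithm, and an additive error at one scale becomes a relative error for the whole path. Second, the variance involves $\zeta$ at two points. We shorten the Riemann--Siegel sum slightly, which costs little in first moment and leaves only diagonal terms in the variance.

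\section{Preliminaries}

The uniform law on $[1,2]$ is a total variation limit of smooth densities compactly supported in $(1,2)$. We may therefore assume that $\tau/T$ has a fixed density of this kind.

We choose $\delta\in(0,\frac1{10})$, then a large $K$, then an integer $r\ge K$, and finally let $T\to\infty$. Implied constants may depend on $\delta$ and on the density, but not on $K$ or $r$ unless indicated. The symbol $o(1)$ refers to $T\to\infty$, and $T$ is always large in terms of $r$. Put
\[
N=\lfloor n-K\rfloor,\qquad \ell_k=n-k,\qquad d_k=\min(k,\ell_k),\qquad u=r^{1/3}.
\]

We write $\bE$ and $\|\cdot\|_q$ for the expectation and norms when $\omega$ is Haar distributed, and $\E$, $\prob$ when $\omega_p=p^{-i\tau}$. For a function $f$ of $\omega$, we write $f(h)$ for its value at $(\omega_pp^{-ih})_p$. Let $\xi=(\omega_p)_{p\le X_r}$. For $r<k\le N$ set
\[
Y_k=\re\sum_{X_{k-1}<p\le X_k}\frac{\omega_p}{\sqrt p},\qquad
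S_r=-\sum_{p\le X_r}\log\Big|1-\frac{\omega_p}{\sqrt p}\Big|,\qquad S_k=S_r+\sum_{r<i\le k}Y_i .
\]
Let $\Pi_k=\prod_{p\le X_k}(1-1/p)^{-1}\asymp e^k$ and $w=w_r=e^{2S_r}/\Pi_r$.

We often use Hoeffding's inequality in the following form. A sum of independent centred variables bounded by $c_p$ is sub-Gaussian, with $L^q$ norm $O((q\sum c_p^2)^{1/2})$.

\subsection{Mean value estimates}
Extend $\omega$ completely multiplicatively. Fix a smooth compactly supported $V:\R\to[0,1]$, equal to $1$ on $[0,\frac12-2\delta]$ and to $0$ on $[\frac12-\delta,\infty)$. Put
\[
R=\sum_{l\ge1}\frac{\omega(l)}{\sqrt l}\,V\Big(\frac{\log l}L\Big),\qquad \kappa=\int_0^\infty V^2 .
\]
A polynomial $Q=\sum_{(a,b)=1}q(a,b)\,\omega(a)\overline{\omega(b)}$ is \emph{short of level $k$} if it involves only primes $p\le X_k$ and only pairs with $ab\le T^{\delta/100}$. For $z\in\mathbb C^2$ let
\[
\cP_k^z=\prod_{p\le X_k}\big(1-\omega_pp^{-1/2-z_1}\big)^{-1}\big(1-\overline{\omega_p}\,p^{-1/2-z_2}\big)^{-1},\qquad \fp_k^z=\cP^z_k/\cP^z_{k-1}.
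\]
A complex measure $\rho$ on $\mathbb C^2$ or $\mathbb C^4$ has \emph{size} $O(B)$ if it is supported where all $|\re z_i|\le8/L$, and $\int(1+L|z|)^A\,d|\rho|\ll_AB$ for every $A$.

\begin{lem}\label{lem:mean}
Let $h,h'\in[0,1]$ and $r\le k\le N$. For every short $Q$ of level $k$, the following hold up to an error $O(T^{-1/10}\|Q\|_2)$, with measures $\rho$ not depending on $Q$.
\begin{enumerate}
\item[(a)] $\E Q=\bE Q$.
\item[(b)] If $\Omega$ is $|\zeta_h|^2$, $\overline{\zeta_h}R(h)$ or $|R(h)|^2$, then $\E[\Omega Q]=\int\bE[Q\,\cP_N^z(h)]\,d\rho$. Here $\rho$ has size $O(e^{\ell_N})$ and total mass $(c_\Omega+O(e^{-K}))L/\Pi_N$, where $c_\Omega$ is $1$, $\int_0^\infty V$ or $\kappa$ respectively.
\item[(c)] $\E[|\zeta_h|^4Q]=\int\bE[Q\,\cP_k^z(h)\cP_k^{z'}(h)]\,d\rho$, with $\rho$ of size $O(e^{4\ell_k})$.
\item[(d)] $\E[|R(h)R(h')|^2Q]=\int\bE[Q\,\cP_N^z(h)\cP_N^{z'}(h')]\,d\rho$, with $\rho$ of size $O_K(1)$. Uniformly for $|h-h'|\ge e^{-r}$, this $\rho$ differs from the tensor square of the measure for $|R|^2$ in (b) by a measure of size $o(1)$.
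\end{enumerate}
\end{lem}

\begin{proof}
If $a\ne b$ and $\min(a,b)\le T^{1-\delta}$, then $\E(a/b)^{i\tau}\ll_AT^{-A}$. Also $\sum|q(a,b)|\le T^{\delta/100}\|Q\|_2$. This gives (a), and shows that only diagonal terms matter for the weights $|R(h)|^2$ and $|R(h)R(h')|^2$. The same holds for $\overline{\zeta_h}R(h)$, because $\zeta_h=\sum_{l\le T}l^{-1/2-i\tau-ih}+O(T^{-1/2})$ by \cite[Theorem 4.11]{Tit}. In that case the diagonal terms have $l\le T^{1/2}$, so we may insert a smooth cutoff $V_0(\log l/L)$ with $V_0=1$ on $[0,\frac12]$.

Write $V(t)=\int\widehat V(v)e^{-(1+iv)t}dv$ with $\widehat V$ rapidly decreasing, and likewise for $V_0$. Each sum over $l$ becomes an integral of Euler products with shift $(1+iv)/L$. Put $\zeta_{>k}(s)=\zeta(s)\prod_{p\le X_k}(1-p^{-s})$. In the last two cases of (b), the primes $p>X_N$ contribute the factor $\zeta_{>N}(1+z_1+z_2)$, whose modulus is at most $\zeta_{>N}(1+2/L)\ll e^{\ell_N}$. In (d), by Ramanujan's identity, they contribute
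\begin{equation}\label{eq:Ram}
\frac{\zeta_{>N}(1+z_1+z_2)\,\zeta_{>N}(1+z_1'+z_2')\,\zeta_{>N}(1+z_1+z_2'+it)\,\zeta_{>N}(1+z_1'+z_2-it)}{\zeta_{>N}(2+z_1+z_2+z_1'+z_2')},
\end{equation}
where $t=h-h'$. This is $O_K(1)$. If $|t|\ge e^{-r}$, the denominator and the two factors containing $t$ tend to $1$ for fixed values of the $v$'s, uniformly in $t$, by the prime number theorem. Dominated convergence completes (d).

For the weight $|\zeta_h|^2$ we use the twisted second moment \cite[Theorem 1]{BCR}. By polarization it gives, for our pairs $(a,b)$,
\[
\E\big[|\zeta_h|^2(a/b)^{-i(\tau+h)}\big]=\frac1{\sqrt{ab}}\,\E\Big[\log\frac{\tau+h}{2\pi ab}+2\gamma\Big]+O(T^{-1/2}),
\]
where $\gamma$ is Euler's constant. On the other hand,
\[
\bE\big[\omega(a)\overline{\omega(b)}\,\cP_N^{(s,s)}\big]=(ab)^{-1/2-s}\prod_{p\le X_N}(1-p^{-1-2s})^{-1}.
\]
By the residue theorem we may take $z=(s,s)$ with $|s|=1/L$, and
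\[
d\rho=\E\Big[\Big(\frac{\tau+h}{2\pi}\Big)^s\Big]\prod_{p\le X_N}(1-p^{-1-2s})\,\frac{1+2\gamma s}{s^2}\,\frac{ds}{2\pi i}.
\]
This has size $O(e^{\ell_N})$. The total masses in (b) are found by taking $Q=1$, since $\E\Omega\sim c_\Omega L$ and $\bE\cP_N^z=\Pi_N(1+O(|z|e^N))$.

For (c) we use the twisted fourth moment of Hughes and Young \cite[Theorem 1.1]{HY}. For shifts of size $O(1/L)$ and coprime $a,b$ with $ab\le T^{1/10}$, it evaluates the smooth mean of
\[
(a/b)^{-it}\,\zeta(\tfrac12+it+z_1)\,\zeta(\tfrac12-it+z_2)\,\zeta(\tfrac12+it+z_1')\,\zeta(\tfrac12-it+z_2')
\]
as a sum of six terms, with error $O(T^{-1/5}(ab)^{7/8})$. Each term is a bounded factor independent of $a,b$, times the meromorphic continuation of the diagonal series, evaluated at a signed permutation of the shifts. That series is $\bE[\omega(a)\overline{\omega(b)}\cP_k^z\cP_k^{z'}]$ times \eqref{eq:Ram}, with $t=0$ and with $k$ in place of $N$.

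Average the four shifts over circles about $0$ of radii $1/L$, $2/L$, $4/L$, $8/L$. The mean above becomes the one with zero shifts. On these circles each factor in the numerator of \eqref{eq:Ram} is $O(e^{\ell_k})$, which proves (c).
\end{proof}

\subsection{Polynomial approximation}
With derivatives taken in $h$, put
\[
H_k=\sum_{i\ge0}\frac{\big(e^{-ik}Y_k^{(i)}(0)\big)^2}{i!},\qquad O_k=\big(9H_k/\ell_k^2\big)^{\lceil \ell_k\rceil}.
\]
(Here $i$ is the summation index.) Call the scale $k$ \emph{regular} if $9H_k\le\ell_k^2$. In that case Taylor's formula and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:regular}
|Y_k(h)|\le\ell_k,\qquad |Y_k'(h)|\le e^k\ell_k\qquad\text{for }|h|\le e^{-k}.
\end{equation}
The polynomial $O_k$ is non-negative, and it is at least $1$ when $k$ is not regular. Since $\|H_k\|_q\ll q$ and $K$ is large,
\begin{equation}\label{eq:Ok}
\|O_k\|_8\le(C/\ell_k)^{\ell_k}\le e^{-200\ell_k}.
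\end{equation}

The \emph{cells} of scale $k$ are the intervals $[j,j+1)\,d_k^{-2}$, $j\in\mathbb Z$, that meet $[-\ell_k,\ell_k]$. A cell and its left endpoint are both denoted by $c$. The next construction is of the kind used in \cite{DGJSV}. The idea of letting the degree decrease as the primes grow comes from \cite{HarMom,RS}, and is also used in \cite{Har,ABR1}.

\begin{lem}\label{lem:poly}
Let $r<k\le N$. There are real polynomials $P_c^\pm$ in the $\omega_p,\overline{\omega_p}$ of scale $k$, of degree $\ell_k^{O(1)}$, such that
\[
P_c^-\le\one\{Y_k\in c,\ k\text{ regular}\}\le\one\{Y_k\in c\}\le P_c^+,\qquad
\sum_ce^{100|c|}\|P_c^+-P_c^-\|_8\ll d_k^{-2}.
\]
\end{lem}

\begin{proof}
Drop the index $k$. If $|c|>\log d$, take $P_c^-=0$ and $P_c^+=(Y/(|c|-1))^{2\lceil|c|\rceil}$. Then $\|P_c^+\|_8\le(C/|c|)^{|c|}\le e^{-200|c|}$, which suffices.

There are $O(d^3)$ other cells. Put $\eta=d^{-1000}$. Choose $\eta^{-1}$-Lipschitz functions $0\le f^-\le\one_c\le f^+\le1$ that agree at distance more than $\eta$ from the endpoints of $c$. By Jackson's theorem, there are polynomials $p^\pm$ of degree at most $q$ within $\eta$ of $f^\pm$ on $[-\eta^{-3},\eta^{-3}]$, where $q\asymp\eta^{-5}$ is even. Outside this interval, Chebyshev's growth bound gives $|p^\pm(t)|\le2(2\eta^3t)^q$. Take
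\[
P_c^+=p^+(Y)+\eta+2(2\eta^3Y)^q,\qquad P_c^-=p^-(Y)-\eta-2(2\eta^3Y)^q-O_k .
\]
The required inequalities hold, and
\[
P_c^+-P_c^-\le(f^+-f^-)(Y)+4\eta+8(2\eta^3Y)^q+O_k .
\]
By the Berry--Esseen theorem, the first term has $L^8$ norm $\ll(\eta+X_{k-1}^{-1/2})^{1/8}\ll d^{-125}$. The third has norm $\ll(C\eta^3\sqrt q)^q\le2^{-q}$, and \eqref{eq:Ok} bounds the last. Since $e^{100|c|}\le d^{100}$, the lemma follows.
\end{proof}

\subsection{Gaussian approximation}
By the prime number theorem, as in \cite[Lemma 2.1]{ABH}, we have $\bE Y_k^2=\frac12+O(e^{-k})$. For $|h-h'|=e^{-j}\le1$,
\begin{equation}\label{eq:cov}
\bE[Y_k(h)Y_k(h')]=\begin{cases}\frac12+O(e^{k-j}+e^{-k})&\text{if }k\le j,\\ O(e^{j-k})&\text{if }k>j.\end{cases}
\end{equation}
Let $\mathcal L$ be the class of positive functions whose logarithm is $100$-Lipschitz in each real variable.

\begin{lem}\label{lem:onescale}
Let $G,G'$ be centred Gaussians of variance $\frac12$, either equal or independent. Let $\Delta$ be the distance between the covariance matrices of $(G,G')$ and $(Y_k(h),Y_k(h'))$. If the shifts have real parts at most $8/L$ in absolute value, then for $f\in\mathcal L$,
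\[
\sum_{c,c'}f(c,c')\,\bE\big[P_c^+(h)P_{c'}^+(h')\,\fp_k^z(h)\fp_k^{z'}(h')\big]=(1+O(\eta_k))\,E\big[f(G,G')e^{2G+2G'}\big],
\]
where $\eta_k=d_k^{-2}+\sqrt\Delta+\min(1,|(z,z')|e^k)$.

There is also a one-point version, with $h'=h$, $G'=G$ and no sum over $c'$. In it one or both factors $\fp_k$ may be omitted, together with the corresponding factors $e^{2G}$. All these statements remain true with $|\fp_k|$ in place of $\fp_k$.
\end{lem}

\begin{proof}
Normalize $f(0)=1$. Then $|\log f(t)|\le100\|t\|_1$, so the Gaussian expectation is of order one, and an additive error $O(\eta_k)$ is enough. The variables $Y_k$ and $\log\fp_k^z$ have bounded exponential moments of every fixed order. We make three replacements, using H\"older's inequality each time.

First, $\log\fp_k^z-2Y_k$ is a sum of independent centred terms of size $O(\min(1,|z|e^k)p^{-1/2}+p^{-1})$. So we may replace $\fp_k^z$, or its modulus, by $e^{2Y_k}$. Second, by Lemma \ref{lem:poly} and the length of the cells, we may replace the sum over cells by $f(Y_k(h),Y_k(h'))$ at a cost $O(d_k^{-2})$.

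Third, mollify $f(t,t')e^{2t+2t'}$ at scale $e^{-k}$, and replace the primes one at a time by Gaussian vectors with the same covariance. This Lindeberg argument costs $O(e^{-k}+e^{2k}\sum_{p>X_{k-1}}p^{-3/2})=O(e^{-k})$. The resulting Gaussian vector can be coupled with $(G,G')$ to within $O(\sqrt\Delta)$ in $L^2$.
\end{proof}

The scales are combined as follows. Suppose that complex measures $\pi_i$ and positive measures $\gamma_i$ satisfy
\[
|\pi_i(f)-\gamma_i(f)|\le\eta_i\gamma_i(f),\qquad |\pi_i|(f)\le(1+\eta_i)\gamma_i(f)\qquad(f\in\mathcal L).
\]
Integrating some variables against a positive measure preserves $\mathcal L$. Replacing the $\pi_i$ one at a time therefore gives
\begin{equation}\label{eq:tensor}
\big|(\otimes_i\pi_i)(F)-(\otimes_i\gamma_i)(F)\big|\le\Big(\prod_i(1+\eta_i)-1\Big)(\otimes_i\gamma_i)(F)\qquad(F\in\mathcal L).
\end{equation}

Call a positive function $F=F(\xi,Y_{r+1},\dots,Y_k)$ \emph{admissible} if $\log F$ is $50$-Lipschitz in each $Y_i$ and $O_r(1)$-Lipschitz in $\xi$, uniformly in $T$. Let $\Gamma F$ be the function of $\xi$ obtained by integrating $F$ when the $Y_i$ are independent Gaussians of mean $0$ and variance $\frac12$. Define $\Gamma^*F$ in the same way with mean $1$. Then
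\begin{equation}\label{eq:tilt}
\Gamma(e^{2S_k}F)=e^{2S_r+k-r}\,\Gamma^*F=(1+O(e^{-r}))\,\Pi_k\,w\,\Gamma^*F .
\end{equation}

Let $\widetilde F$ be the Fej\'er mean of $F$ of order $\lfloor n\rfloor$ in each coordinate of $\xi$. It is admissible, and $\widetilde F=(1+o(1))F$ uniformly. Put
\[
Q_F=\sum_{c_{r+1},\dots,c_k}\widetilde F(\xi,c_{r+1},\dots,c_k)\prod_{r<i\le k}P^+_{c_i}\ \ge0 .
\]
We have $\sum_{i\le N}\ell_i^{O(1)}e^i\ll K^{O(1)}e^{-K}L$. So, for $K$ large, $Q_F$ and all the products formed from it below are short. Finally, let
\[
\mathcal B_k=\{|Y_i|\le\ell_i\text{ for }r<i\le k\},\qquad \cR_k=\{\text{all scales in }(r,k]\text{ are regular}\}\subset\mathcal B_k,
\]
and let $U_k=|\zeta_h|e^{-S_k(h)}$. With $\vartheta$ the Riemann--Siegel phase, put
\[
Z=e^{i\vartheta(\tau+h)}\zeta_h\in\R,\qquad Z_\delta=2\re\big(e^{i\vartheta(\tau+h)}R(h)\big).
\]

\begin{prop}\label{prop:one}
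Let $r\le k\le N$, and let $F$ and $g=g(\xi)$ be admissible. Let all functions other than $g$ be evaluated at a point $h\in[0,1]$.
\begin{enumerate}
\item[(a)] $\E[gF\one_{\mathcal B_k}]\ll\bE[g\Gamma F]$ and $\E[g(1+U_k^4)F\one_{\cR_k}]\ll e^{4\ell_k}\bE[g\Gamma F]$.
\item[(b)] If $k<N$, then $\E[g(1+U_k^4)F\one_{\cR_k\setminus\cR_{k+1}}]\ll e^{-10\ell_k}\bE[g\Gamma F]$.
\item[(c)] If $k=N$ and $\mu=L\,\bE[g\,w\,\Gamma^*F]$, then
\begin{align*}
\E[gZ^2Q_F]&=(1+O(1/K))\mu, & \E[gZ^2|Q_F-F\one_{\cR_N}|]&\ll\mu/K,\\
\E[g|R|^2Q_F]&=(\kappa+O(1/K))\mu, & \E[g(Z-Z_\delta)^2Q_F]&\le(4\delta+O(1/K))\mu .
\end{align*}
\end{enumerate}
\end{prop}

\begin{proof}
All integrands are non-negative, so we may replace $g$ by $\widetilde g$ and apply Lemma \ref{lem:mean}. By Lemma \ref{lem:poly} and independence, $\|Q_F\|_8\le C^n\sup_\xi F(\xi,0)$. Also $\Gamma F$ and $\Gamma^*F$ are $\gg_rC^{-n}\sup_\xi F(\xi,0)$. So the error terms of Lemma \ref{lem:mean} are negligible.

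For fixed shifts and fixed $\xi$, the Haar expectation is the integral of $\widetilde F$ against a product of measures on cells. We apply Lemma \ref{lem:onescale} and \eqref{eq:tensor} to it. We have $\cP_r^z=e^{2S_r}(1+O_r(|z|))$ and
\[
\sum_id_i^{-2}\ll\frac1K,\qquad \sum_{i\le N}\min(1,|z|e^i)\ll\min\big(e^{-K}L|z|,\ \log(2+L|z|)\big).
\]
The relative error is therefore $O(K^{-1}(1+L|z|)^{C})$, and it can be integrated against $|\rho|$. For the three weights of Lemma \ref{lem:mean}(b), this and \eqref{eq:tilt} give
\begin{equation}\label{eq:three}
\E[\widetilde g\,\Omega\,Q_F]=(c_\Omega+O(1/K))\mu .
\end{equation}

For (a), use $F\one_{\mathcal B_k}\ll Q_F$ with the weight $1$, and use the same bound for $Fe^{-4S_k}$ with the weight $|\zeta_h|^4$. For (b), multiply by $O_{k+1}$ as well. The extra scale contributes a factor $O(e^{-200\ell_k})$ by \eqref{eq:Ok}.

The two asymptotics in (c) are cases of \eqref{eq:three}. Next, rounding each $Y_i$ to its cell changes $F$ by a factor $1+O(1/K)$, and
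\[
0\le\prod_iP^+_{c_i}-\prod_i\one\{Y_i\in c_i,\ i\text{ regular}\}\le\sum_j(P^+_{c_j}-P^-_{c_j})\prod_{i\ne j}P^+_{c_i}.
\]
In the $j$-th term, Lemma \ref{lem:poly} saves a factor $O(d_j^{-2})$ at scale $j$. Summing over $j$ gives the bound for $|Q_F-F\one_{\cR_N}|$. Finally,
\[
(Z-Z_\delta)^2=|\zeta_h|^2-4\re(\overline{\zeta_h}R)+2|R|^2+2\re(e^{2i\vartheta}R^2).
\]
The frequencies of $\widetilde gR^2Q_F$ are at most $(1-\delta)L$ in absolute value, whereas $2\vartheta'=L+O(1)$. So the last term is negligible, by repeated integration by parts in $\tau$. The other terms are given by \eqref{eq:three}, and
\[
1-4\int_0^\infty V+2\kappa=2\int_0^{1/2}(1-V)^2\le4\delta. \qedhere
\]
\end{proof}

\begin{prop}\label{prop:two}
Let $F$, with $k=N$, and $g=g(\xi)$ be admissible. Put $\Xi=|R|^2Q_F/(\kappa L)$ and $f=w\,\Gamma^*F$, and let $h,h'\in[0,1]$.
\begin{enumerate}
\item[(a)] If $|h-h'|\ge e^{u-r}$, then $\E[g\,\Xi(h)\Xi(h')]=(1+O(1/K))\,\bE[g\,f(h)f(h')]$.
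\item[(b)] Let $j$ be the integer in $[r,N]$ nearest to $\log(1/|h-h'|)$. Let $F_j$ be the conditional expectation of $F$ under $\Gamma^*$, given the scales up to $j$. Then
\[
\E[\Xi(h)\Xi(h')]\ll_K\bE\big[w\,\Gamma^*(e^{2S_j-j}F_j^2)\big].
\]
\end{enumerate}
\end{prop}

\begin{proof}
Argue as above, using Lemma \ref{lem:mean}(d) and the two-point form of Lemma \ref{lem:onescale}. For (a), take $G,G'$ independent at every scale. By \eqref{eq:cov}, the terms $\sqrt\Delta$ have sum $O(e^{-u/2})=O(1/K)$.

For (b), take $G=G'$ at the scales up to $j$, and take them independent afterwards. The terms $\sqrt\Delta$ now have bounded sum. Integrating over the scales after $j$ gives the bound
\[
\ll_Ke^{-2j}\,\bE\,\Gamma\big[(e^{2S_j}F_j)(\xi(h),\cdot)\,(e^{2S_j}F_j)(\xi(h'),\cdot)\big].
\]
By Cauchy--Schwarz and rotation invariance, this is at most $e^{-2j}\bE\,\Gamma(e^{4S_j}F_j^2)$. Now use \eqref{eq:tilt}.
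\end{proof}

\subsection{Ballot estimates}
Under $E_x$, let $B$ be a Brownian motion on $[0,J]$ started at $x$, with variance $\frac12$ per unit time. When it is killed at $0$, its transition density is
\begin{equation}\label{eq:kernel}
p_J(x,v)=\frac{e^{-(x-v)^2/J}\big(1-e^{-4xv/J}\big)}{\sqrt{\pi J}}\ll\min\Big(\frac vJ,\frac{xv}{J^{3/2}}\Big).
\end{equation}
For $|\e|\le\frac1{200}$, put $y_\e=\min(\sqrt n,1/\e_+)$ and
\[
A_J=\begin{cases}\min\big((1+J)^{-1/2},\ \e^{-2}(1+J)^{-3/2}\big)&\text{if }\e\ge0,\\ \big((1+J)^{-1/2}+|\e|\big)e^{\e^2J/4}&\text{if }\e<0.\end{cases}
\]
Integrating \eqref{eq:kernel}, and completing the square when $\e<0$, we get
\begin{equation}\label{eq:positive}
E_x[e^{-\e B_J};\ \inf B>0]\ll(1+x)e^{\e_-x}A_J\qquad(x\ge0).
\end{equation}
The definition of $A_J$ also gives
\begin{equation}\label{eq:AJ}
A_J\ll A_n\,n^{3/2}\min\big(y_\e^{-2}(1+J)^{-1/2},\ (1+J)^{-3/2}\big)\qquad(0\le J\le n).
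\end{equation}
The next lemma bounds the contribution of paths that do not stay positive, but are penalized for crossing a logarithmic barrier.

\begin{lem}\label{lem:ballot}
Let $0\le J\le n$ be an integer and $r_1,r_2\ge0$. Suppose that
\[
0\le b_i\le5\log\big(1+\min(r_1+i,\ r_2+J-i)\big),
\]
and put $\sigma=\max_{i=0,\dots,J}(-B_i-b_i)_+$. Then for all $x\in\R$,
\[
E_x[e^{-\e B_J-5\sigma};\ \inf B\le0]\ll A_n\Big(\frac n{1+J}\Big)^{3/2}\Big((1+r_1+|x|)^{1/4}+\frac{(1+|x|)(1+r_2)^{1/4}}{y_\e^{1/2}}\Big).
\]
\end{lem}

\begin{proof}
The case $J=0$ is immediate. Otherwise, suppose that $\inf B\in(-j-1,-j]$ is attained in $[i,i+1]$. Suppose also that $B+j+1$ lies in $(s,s+1]$ at time $i$, and in $(s',s'+1]$ at time $i+1$. Here $j,s,s'\ge0$ are integers. The path $B+j+1$ is positive, and we apply the Markov property at times $i$ and $i+1$.

By \eqref{eq:kernel}, the first segment contributes $O((1+s)(1+j)t_i)$, where
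\[
t_i=\min\big((1+i)^{-1},\ (1+|x|)(1+i)^{-3/2}\big).
\]
The middle segment oscillates by at least $\max(s,s')-1$, which has probability $O(e^{-c(s^2+s'^2)})$. By \eqref{eq:positive}, the last segment contributes $O((1+s')e^{|\e|(j+s')}A_{J-1-i})$. Moreover $\sigma\ge(j-s-b_i)_+$. Summing over $j$, and then over $s$ and $s'$, bounds the expectation by
\[
\ll\sum_{0\le i<J}(1+b_i)^2e^{|\e|b_i}\,t_i\,A_{J-1-i}\ll\sum_{0\le i<J}\big(1+\min(r_1+i,r_2+J-i)\big)^{1/20}\,t_i\,A_{J-1-i}.
\]
Insert \eqref{eq:AJ}. For $i\le J/2$, use $\sum_i(1+r_1+i)^{1/20}t_i\ll(1+r_1+|x|)^{1/4}$. For $i>J/2$, use $t_i\ll(1+|x|)(1+J)^{-3/2}$ and
\[
\sum_{l\ge1}(r_2+l)^{1/20}\min(y_\e^{-2}l^{-1/2},l^{-3/2})\ll(1+r_2)^{1/4}y_\e^{-1/2}.\qedhere
\]
\end{proof}

\section{Proof of Theorems \ref{thm:moments}, \ref{thm:levels} and \ref{thm:paths}}

Let $\e=\beta-2\to0$. In the setting of Theorem \ref{thm:moments}, put $\psi=\psi_*=1$. In the setting of Theorem \ref{thm:paths}, let $\psi$ be $1$-Lipschitz with values in $[1,2]$, and let $\psi_*$ be the claimed limit. Such functions determine weak convergence, so they suffice. Define
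\[
\theta=1-\frac mn=\frac{3\log n}{4n},\qquad \e'=\e+2\theta,\qquad \fa=\frac2{\sqrt{\pi n}}\,\Lambda(\e'\sqrt n).
\]
Then $\fa\asymp A_n$, with $A_n$ formed from $\e'$. Note also that $\theta t\le\frac34\log t$ for $3\le t\le n$. We will compare
\[
I=\frac1{\fa\,L\,e^{\e m}}\int_0^1\psi(\cX_h)\,|\zeta_h|^{2+\e}\,dh
\]
with a function of the small primes. Put $x=r-S_r$ and
\[
M_r=\int_0^1(x_+w)(h)\,dh,\qquad \nu=\int_0^1\big((|x|+u)w\big)(h)\,dh,\qquad g=\frac1{1+\nu}.
\]

\begin{prop}\label{prop:main}
For every $\alpha>0$ one can choose $\delta$ and $K$ so that, for all large $r$,
\[
\limsup_{T\to\infty}\E\min\big(1,\ g\,|I-\psi_*M_r|\big)\le\alpha .
\]
\end{prop}

We first record the Gaussian estimates that the proof needs. Under Haar measure weighted by $w$, the terms of $S_r$ are independent, with mean and second moment $O(1/p)$. Hence $\bE\nu\ll r$. Define the depth of the walk, a barrier and two penalties by
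\begin{gather*}
D_k=\frac mn\,k-S_k,\qquad b_k=5\log(r+d_k),\\
\sigma_k=\max_{r\le i\le k}(-D_i-b_i)_+,\qquad \sigma_k'=\max_{r\le i\le k}(u-D_i)_+ .
\end{gather*}
Put $F^+=e^{-\e D_N-10\sigma_N}$ and $F^-=e^{-\e D_N-10\sigma'_N}$, so that $F^-\le F^+$. The functions $\psi F^\pm$ and $g$ are admissible.

Under $\Gamma^*$, the sequence $(D_{r+i})_{i\le J}$ is $B$ with an added drift $-\theta$, started from $x-\theta r$ and sampled at integer times. By Girsanov's formula, the drift amounts to the factor
\begin{equation}\label{eq:Girsanov}
e^{-2\theta(B_J-B_0)-\theta^2J}.
\end{equation}
Since $x=O_r(1)$ and $\theta^2n\to0$, its effect is to replace $\e$ by $\e'$, up to a factor $1+o(1)$.

\begin{lem}\label{lem:gauss}
Uniformly in $\xi$ and in $r\le k\le N$, with absolute implied constants,
\[
\Gamma^*e^{-\e D_k-5\sigma_k}\ll\ell_k^2\,(|x|+u)\,\fa,\qquad
\Gamma^*(\psi F^\pm)=\fa\,\big(\psi_*x_++O(u+|x|/u)\big).
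\]
\end{lem}

\begin{proof}
The first bound follows from \eqref{eq:positive}, \eqref{eq:AJ} and Lemma \ref{lem:ballot}, with $J=k-r$, $r_1=2r$ and $r_2=r+\ell_k$. Indeed $n/(1+J)\ll\ell_k$ and $y_{\e'}\to\infty$.

Now let $J=N-r$. For $t$ in a bounded set, \eqref{eq:kernel} gives
\[
E_t[e^{-\e'B_J};\ \inf B>0]=(t_++o(1))\int_0^\infty\frac{4v\,e^{-v^2/n-\e'v}}{\sqrt\pi\,n^{3/2}}\,dv=(t_++o(1))\,\fa ,
\]
because the integral is carried by $v=o(n)$.

Given its endpoints, a Brownian path conditioned to be positive is a three-dimensional Bessel bridge, whose law is continuous in the endpoints. Under the weighted measure above, $B_J/\sqrt{n/2}$ tends to $0$ if $\e\sqrt n\to+\infty$, and it tends to the Rayleigh law if $\e\sqrt n\to0$. The rescaled path therefore converges to the excursion in the first case and to the meander in the second. Since $\sqrt{n/2}\,\cX(k/n')=D_k+O_r(\log n)$, inserting $\psi$ multiplies the last display by $\psi_*+o(1)$.

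On $\{\inf B>u\}$ both penalties vanish. This gives the lower bound $\fa(\psi_*(x-u)_++o(1))$. For the upper bound, the event $\{\inf B>0\}$ contributes at most $\fa(\psi_*x_++o(1))$. By Lemma \ref{lem:ballot}, its complement contributes $O(\fa(r+|x|)^{1/4})$.
\end{proof}

\subsection{Construction of the barrier}
Let $\cG$ be the event that $\sigma_k(h)=0$ for all $h\in[0,1]$ and $r\le k\le N$ such that $\cR_k$ holds at $h$.

\begin{lem}\label{lem:barrier}
We have $\limsup_T\prob(\cG^c)\to0$ as $r\to\infty$. Also, the Haar probability that $\min_{[0,1]}x\ge-4\log r$ tends to $1$.
\end{lem}

\begin{proof}
Let $\Sigma_k=\re\sum_{p\le X_k}\omega_pp^{-1/2}$, and first take $r\le k\le n/2$. The even Haar moments of $\Sigma_k$ and of its derivative $\Sigma_k'$ are at most those of Gaussians with the same variances. These variances are $k/2+O(1)$ and $O(e^{2k})$. By Lemma \ref{lem:mean}(a) and H\"older's inequality,
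\[
\E\max_{[0,1]}\Sigma_k^{2k}\le\E\Sigma_k^{2k}+2k\int_0^1\E\big|\Sigma_k^{2k-1}\Sigma_k'\big|(h)\,dh\ll\sqrt k\,e^k\,(k^2/e)^k=\sqrt k\,k^{2k}.
\]
So $\max\Sigma_k>k+2\log k$ with probability $O(k^{-3})$. Next, $S_r-\Sigma_r=\frac12\re\sum_{p\le X_r}\omega_p^2/p+O(1)$. Its supremum norm on $[0,1]$ has bounded mean square, because $\sum_p(\log p)^2/p^2<\infty$. Thus, outside an event of probability $O((\log r)^{-2})$, we have $D_k\ge-4\log k\ge-b_k$ on $[0,1]$ for all $r\le k\le n/2$. The same argument under Haar measure, with $k=r$, gives the second claim.

It remains to consider $k>n/2$ and a point $h$ at which $\cR_k$ holds, $\sigma_{k-1}=0$ and $D_k<-b_k$. By \eqref{eq:regular}, within distance $ce^{-k}/\ell_k$ of $h$ the event $\mathcal B_k$ holds and each $D_i$, $i\le k$, moves by at most $1$. There the admissible function
\[
F=\exp\big(-5\sigma_{k-1}-4(D_k+b_k)_+\big)
\]
is at least $e^{-9}$. By Markov's inequality, Proposition \ref{prop:one}(a) and \eqref{eq:tilt}, the probability that such a point exists is
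\[
\ll\ell_ke^k\,\bE\Gamma F\ll\ell_ke^{2k}\,\bE[w\,\Gamma^*(e^{-2S_k}F)]\le\ell_k\,n^{3/2}e^{-2b_k}\,\bE\big[w\,\Gamma^*e^{-D_k/400-5\sigma_{k-1}}\big].
\]
In the last step we used $e^{2\theta k}\le n^{3/2}$ and $-2|D_k+b_k|\le-D_k/400$. Integrate over the last increment, and apply \eqref{eq:positive} and Lemma \ref{lem:ballot} with exponent $\frac1{400}+2\theta$. The Gaussian expectation is $\ll n^{-3/2}(|x|+u)(r+\ell_k)^{1/4}$. The sum over $k$ is therefore
\[
\ll\bE\nu\sum_{\ell\ge1}\ell\,(r+\ell)^{-39/4}\ll r^{-6}.\qedhere
\]
\end{proof}

\subsection{The first moment}
From now on $F=\psi F^-$ and $Q=Q_F$, and $\Xi$ and $f$ are as in Proposition \ref{prop:two}. Choose a smooth $\varphi:\R\to[0,1]$, supported in $(0,1)$ and depending only on $r$, such that $\int_0^1(1-\varphi)(|x|+u)w\,dh\le1/u$ for every $\xi$. Put
\[
\lambda_r=\bE\min(1,uW_r)+1/u .
\]
By \eqref{eq:SW}, $\lambda_r\to0$. Lemma \ref{lem:gauss} gives, with absolute constants,
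\begin{equation}\label{eq:f}
g\int_0^1w\,\Gamma^*(\psi F^\pm)\,dh\ll\fa,\qquad \bE\Big[g\,\Big|\frac1\fa\int\varphi f\,dh-\psi_*M_r\Big|\Big]\ll\lambda_r .
\end{equation}
The pointwise bound behind the second estimate is a fixed continuous function of $\xi$. Since $(p^{-i\tau})_{p\le X_r}$ equidistributes, the estimate also holds with $\E$ in place of $\bE$.

\begin{lem}\label{lem:first}
With an absolute constant $C$,
\[
\E\Big[g\one_\cG\Big|I-\frac1\fa\int\varphi\,\Xi\,dh\Big|\Big]\le C\sqrt\delta+O(K^{-1/2}+\lambda_r).
\]
\end{lem}

\begin{proof}
We modify $I$ in four steps, and measure the cost of each in the norm of the statement.

\emph{Step 1: irregular points.} Suppose that $\cR_k\setminus\cR_{k+1}$ holds at $h$. On $\cG$ we have $\sigma_k=0$ there, and so
\[
|\zeta_h|^{2+\e}e^{-\e m}\le(1+U_k^4)\,e^{\ell_k}\,e^{2S_k-\e D_k-5\sigma_k}.
\]
By Proposition \ref{prop:one}(b), \eqref{eq:tilt} and Lemma \ref{lem:gauss}, removing all such points costs $\ll\sum_{k<N}\ell_k^2e^{-10\ell_k}\ll1/K$.

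\emph{Step 2: the exponent.} We have
\[
|\zeta_h|^{2+\e}e^{-\e m}=Z^2e^{-\e D_N}\big(U_Ne^{-\ell_Nm/n}\big)^\e=Z^2e^{-\e D_N}+O_K\big(|\e|(1+U_N^4)e^{2S_N-\e D_N}\big).
\]
On $\cG$, we have $e^{-\e D_N}=F^+$ wherever $\cR_N$ holds. By Proposition \ref{prop:one}(a) and \eqref{eq:f}, the error term costs $O_K(|\e|)=o(1)$. We are left with $(\fa L)^{-1}\int_0^1Z^2\psi F^+\one_{\cR_N}dh$.

\emph{Step 3: passage to a polynomial.} The difference $\psi F^+-\varphi F$ is non-negative. Apply Proposition \ref{prop:one}(c) and Lemma \ref{lem:gauss} to $\psi F^+$ and to $F$, and subtract. This shows that replacing $\psi F^+$ by $\varphi F$ costs $O(1/K+\lambda_r)$. By Proposition \ref{prop:one}(c) again, replacing $F\one_{\cR_N}$ by $Q$ costs $O(1/K)$. By the same proposition and Cauchy--Schwarz, replacing $Z^2$ by $Z_\delta^2$ then costs at most $C\sqrt\delta+O(K^{-1/2})$.

\emph{Step 4: the oscillating term.} We have $Z_\delta^2Q=2\kappa L\,\Xi+2\re(e^{2i\vartheta}R^2Q)$. Since $|2\kappa-1|\le4\delta$, replacing $2\kappa$ by $1$ costs at most $C\delta+O(1/K)$. For the other term, write
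\[
e^{2i\vartheta(\tau+h)}=e^{2i\vartheta(\tau)}e^{ivh}e^{iLh}+O(1/T),\qquad v=\log\frac\tau{2\pi T}=O(1).
\]
As a function of $h$, the product $e^{iLh}(R^2Q)(h)$ has all its frequencies at least $\delta L$. Integrate by parts $A$ times against $\varphi(h)e^{ivh}$. This divides each coefficient of $R^2Q$ by a number of modulus at least $(\delta L)^A$. Only diagonal terms contribute to the mean square of the resulting polynomial, so
\[
\E\Big|\int\varphi\,e^{2i\vartheta}R^2Q\,dh\Big|\ll_{A,r}L^{-A}\|R^2Q\|_2 .
\]
Here $\|R^2Q\|_2\le\|R\|_8^2\|Q\|_4\ll_rL^{O(1)}$ and $\fa\gg n^{-3/2}$. For large $A$ the cost is $o(1)$.
\end{proof}

\subsection{The second moment}

\begin{lem}\label{lem:second}
We have
\[
\E\Big[g^2\Big(\int\varphi\,\Xi\,dh-\int\varphi f\,dh\Big)^2\Big]\le\big(O(1/K)+O_K(re^{-u})\big)\,\fa^2 .
\]
\end{lem}

\begin{proof}
Expand the square, and put $\Sigma=\bE[g^2(\int\varphi f)^2]$. By \eqref{eq:f}, $\Sigma\ll\fa^2$. The function $g^2\int\varphi f$ is admissible, so the cross term is $-2(1+O(1/K))\Sigma$ by Proposition \ref{prop:one}(c). The term without $\Xi$ is $(1+o(1))\Sigma$, by Fej\'er approximation and Lemma \ref{lem:mean}(a). In the remaining term, the pairs with $|h-h'|\ge e^{u-r}$ contribute at most $(1+O(1/K))\Sigma$, by Proposition \ref{prop:two}(a). The main terms cancel, and only the close pairs remain.

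For these we use $g\le1$ and Proposition \ref{prop:two}(b). The close pairs with a given index $j$ have measure $O(e^{u-j})$. Put $t=D_j-u$. We have
\[
10\sigma_N'\ge5\sigma'_j+5\max_{j\le i\le N}(u-D_i)_+ .
\]
Apply \eqref{eq:Girsanov}, \eqref{eq:positive}, \eqref{eq:AJ} and Lemma \ref{lem:ballot} to the walk $D-u$ after time $j$, with zero barrier and $r_1=r_2=0$. This gives
\[
F_j\ll_Ke^{-5\sigma_j'+|t|/4}\,\fa\,(n/\ell_j)^{3/2}.
\]
Since $e^{2S_j-j}=e^{j-2\theta j-2u-2t}$ and $\sigma'_j\ge t_-$, it follows that
\[
e^{2S_j-j}F_j^2\ll_K\fa^2\,e^{j-2\theta j-2u}\,(n/\ell_j)^3\,e^{-t/400-5\sigma_j'}.
\]
The same estimates, applied before time $j$, show that
\[
\Gamma^*e^{-t/400-5\sigma'_j}\ll(|x|+u)(1+j-r)^{-3/2}.
\]
The close pairs therefore contribute
\[
\ll_K\fa^2e^{-u}\,\bE\nu\sum_{j=r}^N\frac{e^{-2\theta j}\,n^3}{\ell_j^3\,(1+j-r)^{3/2}} .
\]
The terms with $j\le n/2$ have bounded sum. For $j>n/2$ we have $e^{-2\theta j}=n^{-3/2}e^{2\theta\ell_j}\le(\ell_j/n)^{3/2}$, so the $j$-th term is $O(\ell_j^{-3/2})$. As $\bE\nu\ll r$, the lemma follows.
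\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Combine Lemmas \ref{lem:barrier}, \ref{lem:first} and \ref{lem:second} with \eqref{eq:f}. Take $\delta$ small, then $K$ large, then $r$ large.
\end{proof}

\subsection{Identification of the limit}

\begin{lem}\label{lem:limit}
Under Haar measure, as $r\to\infty$, we have $\nu-M_r\to0$ in probability and $M_r\to\frac{\sqrt\pi}2\cM$ in law.
\end{lem}

\begin{proof}
By Lemma \ref{lem:barrier}, $0\le\nu-M_r\le(u+4\log r)W_r$ with probability tending to one. The right side tends to $0$ in probability by \eqref{eq:SW}.

For the second claim, run the proof of Proposition \ref{prop:main} with $\e=0$, $\psi=1$ and Haar distributed $\omega$. Put $Lw_N(h)$ in place of both $Z^2=|\zeta_h|^2$ and $|R(h)|^2/\kappa$. The passage through $Z_\delta$ is then not needed. The only other arithmetic input was Lemma \ref{lem:mean}, which now holds exactly, with point masses at $z=0$. The mass for $|\zeta_h|^2$ is $L/\Pi_N$, the measure in (d) is an exact tensor square, and the mass in (c) is
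\[
L^2\,\Pi_N^{-2}\prod_{X_k<p\le X_N}\bE|1-\omega_pp^{-1/2}|^{-4}\ll e^{4\ell_k}.
\]
So Proposition \ref{prop:main} holds with $I=W_N/\fa$. Here $\fa\sim2/\sqrt{\pi n}$, so this $I$ converges in law to $\frac{\sqrt\pi}2\cM$, by \eqref{eq:SW}.

If $g|I-M_r|\le\frac14$ and $\nu\le M_r+1$, then $M_r\le2I+1$. Hence $M_r$ and $\nu$ are tight. The factor $g$ can then be dropped, and the convergence follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:moments} and \ref{thm:paths}]
Write $I=I_{\beta,\psi}$. For fixed $r$, the law of $(M_r,\nu)$ under $\prob$ tends to its Haar law. By Proposition \ref{prop:main} and Lemma \ref{lem:limit},
\[
\lim_{r\to\infty}\limsup_{T\to\infty}\prob\big(|I_{\beta,\psi}-\psi_*M_r|>\alpha\big)=0\qquad\text{for all }\alpha>0 .
\]
Thus $I_{2,1}\to\frac{\sqrt\pi}2\cM$ in law. Since $\cM>0$, we also get $I_{\beta,\psi}/I_{2,1}\to\psi_*$ in probability. This proves Theorem \ref{thm:paths}.

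For Theorem \ref{thm:moments}, it remains to check that
\[
\tfrac{\sqrt\pi}2\,\fa\,Le^{\e m}=Ln^{-1/2}e^{\e m}\Lambda(\e'\sqrt n)\sim\cN_\beta .
\]
Note that $(\e'-\e)\sqrt n\to0$. For $\e\ge0$ the claim holds because $\log\Lambda$ is Lipschitz on $[0,\infty)$. For $\e<0$, use that $\log\Lambda(s)-s^2/4$ is Lipschitz on $(-\infty,1]$. This gives $\Lambda(\e'\sqrt n)\sim e^{\e\theta n}\Lambda(\e\sqrt n)$, and $e^{\e m+\e\theta n}=L^\e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:levels}]
Realize $\tau/T$ on a single probability space. By passing to subsequences, we may assume that $y^2/n\to c\in[0,\infty]$. Suppose first that $c<\infty$. Let $\mu_T$ be the image of the measure
\[
\frac n{y^2}\,\frac{|\zeta_h|^2\,dh}{\int_0^1|\zeta_{h'}|^2dh'}
\]
under the map $h\mapsto(m-\log|\zeta_h|)/y$. For $s>0$, Theorem \ref{thm:moments} with $\beta=2+s/y$ gives
\[
\int e^{-sv}\mu_T(dv)=(1+o_P(1))\,\frac n{y^2}\,\Lambda\Big(\frac{s\sqrt n}y\Big)\longrightarrow\int_0^\infty2v\,e^{-cv^2-sv}\,dv .
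\]
Along a further subsequence, this holds almost surely for all rational $s>0$. By the continuity theorem for moment generating functions, $e^{-v}\mu_T(dv)$ then converges weakly to $2ve^{-cv^2-v}\one_{v>0}\,dv$. Integrating the bounded function $e^v\one_{v<1}$ proves \eqref{eq:levels}. The case $c=\infty$ follows by monotonicity in $y$.

Finally,
\[
2e^{2m}\int_{-\infty}^ye^{-2v}\,\mathcal H(v)\,dv=\int_0^1\big(|\zeta_h|^2-e^{2m-2y}\big)_+dh .
\]
The right side is at most the left side of \eqref{eq:levels}. It is at least $1-e^{-2\sqrt y}$ times the same quantity at $y-\sqrt y$. It is therefore $(1+o_P(1))(1-e^{-y^2/n})\,\cM_TL/\sqrt n$. Since $e^{2m}=L^2n^{-3/2}$, this is \eqref{eq:volume}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} E.~A\"{\i}d\'ekon and Z.~Shi. The Seneta--Heyde scaling for the branching random walk. \emph{Ann. Probab.} 42, 2014.

\bibitem{ABBRS} L.-P.~Arguin, D.~Belius, P.~Bourgade, M.~Radziwi\l\l{} and K.~Soundararajan. Maximum of the Riemann zeta function on a short interval of the critical line. \emph{Comm. Pure Appl. Math.} 72, 2019.

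\bibitem{ABH} L.-P.~Arguin, D.~Belius and A.~J.~Harper. Maxima of a randomized Riemann zeta function, and branching random walks. \emph{Ann. Appl. Probab.} 27, 2017. arXiv:1506.00629.

\bibitem{ABR1} L.-P.~Arguin, P.~Bourgade and M.~Radziwi\l\l. The Fyodorov--Hiary--Keating conjecture. I. arXiv:2007.00988.

\bibitem{ABR2} L.-P.~Arguin, P.~Bourgade and M.~Radziwi\l\l. The Fyodorov--Hiary--Keating conjecture. II. arXiv:2307.00982.

\bibitem{AHK} L.-P.~Arguin, L.~Hartung and N.~Kistler. High points of a random model of the Riemann-zeta function and Gaussian multiplicative chaos. arXiv:1906.08573.

\bibitem{AOR} L.-P.~Arguin, F.~Ouimet and M.~Radziwi\l\l. Moments of the Riemann zeta function on short intervals of the critical line. \emph{Ann. Probab.} 49, 2021.

\bibitem{BCR} S.~Bettin, V.~Chandee and M.~Radziwi\l\l. The mean square of the product of the Riemann zeta function with Dirichlet polynomials. \emph{J. Reine Angew. Math.} 729, 2017.

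\bibitem{Bra} M.~Bramson. Maximal displacement of branching Brownian motion. \emph{Comm. Pure Appl. Math.} 31, 1978.

\bibitem{CMM} X.~Chen, T.~Madaule and B.~Mallein. On the trajectory of an individual chosen according to supercritical Gibbs measure in the branching random walk. arXiv:1507.04506.

\bibitem{CHL} A.~Cortines, L.~Hartung and O.~Louidor. The structure of extreme level sets in branching Brownian motion. arXiv:1703.06529.

\bibitem{DGJSV} I.~Diakonikolas, P.~Gopalan, R.~Jaiswal, R.~Servedio and E.~Viola. Bounded independence fools halfspaces. \emph{SIAM J. Comput.} 39, 2010.

\bibitem{DRSV} B.~Duplantier, R.~Rhodes, S.~Sheffield and V.~Vargas. Critical Gaussian multiplicative chaos: convergence of the derivative martingale. \emph{Ann. Probab.} 42, 2014.

\bibitem{Faz} A.~Fazzari. Weighted value distributions of the Riemann zeta function on the critical line. arXiv:2101.08036.

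\bibitem{Fla} G.~Flath. The number of particles at sublinear distances from the tip in branching Brownian motion. arXiv:2504.20833.

\bibitem{FHK} Y.~V.~Fyodorov, G.~A.~Hiary and J.~P.~Keating. Freezing transition, characteristic polynomials of random matrices, and the Riemann zeta function. \emph{Phys. Rev. Lett.} 108, 170601, 2012.

\bibitem{FK} Y.~V.~Fyodorov and J.~P.~Keating. Freezing transitions and extreme values: random matrix theory, and disordered landscapes. \emph{Philos. Trans. R. Soc. A} 372, 20120503, 2014.

\bibitem{HarMom} A.~J.~Harper. Sharp conditional bounds for moments of the Riemann zeta function. arXiv:1305.4618.

\bibitem{Har} A.~J.~Harper. On the partition function of the Riemann zeta function, and the Fyodorov--Hiary--Keating conjecture. arXiv:1906.05783.

\bibitem{HY} C.~P.~Hughes and M.~P.~Young. The twisted fourth moment of the Riemann zeta function. \emph{J. Reine Angew. Math.} 641, 2010.

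\bibitem{Mad} T.~Madaule. First order transition for the branching random walk at the critical parameter. \emph{Stochastic Process. Appl.} 126, 2016.

\bibitem{Naj} J.~Najnudel. On the extreme values of the Riemann zeta function on random intervals of the critical line. \emph{Probab. Theory Related Fields} 172, 2018.

\bibitem{Oui1} F.~Ouimet. Poisson--Dirichlet statistics for the log-modulus of the Riemann zeta function on expanding intervals near the critical line. arXiv:2610.22821.

\bibitem{Oui2} F.~Ouimet. Convergence in law of the maximum of the Riemann zeta function on expanding intervals near the critical line. arXiv:2611.01905.

\bibitem{Pain} M.~Pain. The near-critical Gibbs measure of the branching random walk. arXiv:1703.09792.

\bibitem{RS} M.~Radziwi\l\l{} and K.~Soundararajan. Moments and distribution of central $L$-values of quadratic twists of elliptic curves. \emph{Invent. Math.} 202, 2015.

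\bibitem{SW} E.~Saksman and C.~Webb. The Riemann zeta function and Gaussian multiplicative chaos: statistics on the critical line. \emph{Ann. Probab.} 48, 2020.

\bibitem{Tit} E.~C.~Titchmarsh. \emph{The theory of the Riemann zeta-function}. Second edition, Oxford University Press, 1986.

\end{thebibliography}

\end{document}
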